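\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{subsection}

\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\O{\mathcal O}
\def\CC{\mathcal C}
\def\HH{\mathcal H}
\def\PP{\mathcal P}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fb{\mathfrak b}
\def\fn{\mathfrak n}
\def\fgl{\mathfrak{gl}}
\def\fsl{\mathfrak{sl}}
\def\la{\lambda}
\def\bla{{\boldsymbol\lambda}}
\def\bmu{{\boldsymbol\mu}}
\def\bga{{\boldsymbol\gamma}}
\def\bOm{{\boldsymbol\Omega}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\End{\operatorname{End}}
\def\str{\operatorname{str}}
\def\ch{\operatorname{ch}}
\def\hgt{\operatorname{ht}}
\def\ct{\operatorname{ct}}
\def\val{\operatorname{val}}
\def\eu{\operatorname{eu}}
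\def\op{\operatorname{op}}

\begin{document}
\title[Category $\O$ for affine $\fgl(m|n)$]
{Category $\O$ for affine $\fgl(m|n)$: Characters, Cohomology and Koszulity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper solves the irreducible character problem in Category $\O$ for the affine Lie
superalgebra of $\fgl(m|n)$ away from the critical level. We cut each block down to finite
pieces by a truncation followed by a quotient, and prove that each piece is equivalent to a
subquotient of Category $\O$ for a cyclotomic rational Cherednik algebra, where the
multiplicities are known. The equivalence holds for all highest weights and all noncritical
levels, and it also determines the $\fn^+$-cohomology of the simple modules. For integral
weights and integral shifted level $\kappa$ with $|\kappa|\ge2$, we write out the resulting
Kazhdan-Lusztig formula and show that the finite pieces are Koszul.
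\end{abstract}

\maketitle

\section{Introduction}

In 1979, Kazhdan and Lusztig \cite{KL} conjectured a formula for the characters of the simple
highest weight modules of a complex semisimple Lie algebra. Its analogue for affine Lie algebras
is now a theorem at every noncritical level, by work of Kashiwara and Tanisaki \cite{KT1,KT2}.
Lie superalgebras are harder, because isotropic roots link weights which are not conjugate under
the Weyl group. For $\fgl(m|n)$, the finite-dimensional irreducible characters were found by
Serganova \cite{Se1}. Brundan \cite{Br} conjectured a formula for all of Category $\O$, which was
proved by Cheng, Lam and Wang \cite{CLW} and again by Brundan, Losev and Webster \cite{BLW}.

The character problem for affine Lie superalgebras goes back to Kac and Wakimoto
\cite{KW1,KW2}, who connected it with number theory. It has been solved for several special
families of modules. Serganova \cite{Se2} treated typical integrable modules, Gorelik and Kac
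\cite{GK} proved the Kac-Wakimoto formula for large classes of relatively integrable modules, and
Gorelik and Serganova \cite{GS} described the integrable modules for affine $\fsl(1|n)$. Cheng,
Kwon and Wang \cite{CKW} used super duality to treat parabolic categories for a class of Kac-Moody
superalgebras. As far as we know, there has been no formula for affine $\fgl(m|n)$, with $m$ and
$n$ general, which applies to an arbitrary highest weight.

Boe, Nakano and Wiesner \cite{BNW} showed how to carry Kazhdan-Lusztig theory to an algebra with
no Weyl group at all, the Virasoro algebra. They replace an infinite block by finite highest
weight categories in the sense of \cite{CPS}, using a truncation when projectives are missing and
a quotient when lengths are infinite. Neither operation changes the extensions between Verma
modules and simple modules, which are given by $\fn^+$-cohomology. An atypical block of an affine
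superalgebra can have both defects, so we apply the two operations together. In \cite{BNW} the
finite pieces are then analyzed with the Feigin-Fuchs classification of maps between Verma
modules. No such classification is available here, and our main task is to identify the pieces in
another way.

We prove that every finite piece is a subquotient of Category $\O$ for the rational Cherednik
algebra of $G(m+n,1,d)$, for large $d$ (Theorem \ref{SS:Main}). A weight $\la$ corresponds to a
multipartition $\bla$ made of $m$ long rows and $n$ long columns, and
$$
[M(\la):L(\mu)]=[\Delta(\bla):L(\bmu)],\qquad
\operatorname{H}^i(\fn^+,L(\la))^{\mu}\cong\Ext^i(\Delta(\bmu),L(\bla)).
$$
The only hypothesis is that the level is not critical. The multiplicities on the Cherednik side
were determined by Rouquier, Shan, Varagnolo and Vasserot \cite{RSVV}, Losev \cite{Lo} and Webster
\cite{We}, so this gives all the irreducible characters. In Section \ref{S:KL} we make the answer
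explicit in the integral case, in terms of Kazhdan-Lusztig polynomials of affine symmetric groups,
and deduce Koszulity.

Our functor is a variant of the coinvariant functors introduced for affine Lie algebras by
Arakawa, Suzuki and Tsuchiya \cite{AST}, Suzuki \cite{Su}, and Varagnolo and Vasserot \cite{VV}.
The comparison of categories through a generically semisimple deformation follows Fiebig \cite{Fi}
and Rouquier \cite{Ro}, and finite subquotients also play a central role in \cite{BLW}. The new
point is that, when the rows and columns are long, the polynomial part of the Cherednik algebra
records the action of $\fn^-$ exactly, and a single Dunkl operator records the action of $\fn^+$.
For this reason we need neither a fusion product nor exactness of the functor on all of $\O$.

\section{Notation and Preliminaries}

\subsection{}\label{SS:Algebra}
Let $\ell=m+n\ge2$. Fix a function $p\colon\Z\to\{0,1\}$ of period $\ell$ which equals $1$ at
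exactly $n$ of the integers $1,\dots,\ell$. The choice of $p$ is a choice of Borel subalgebra. Put
$\sigma_i=(-1)^{p(i)}$, and $\rho_k=\sigma_1+\dots+\sigma_{k-1}$ for $1\le k\le\ell$. Write each
integer as $i=\bar\imath+\ell[i]$ with $1\le\bar\imath\le\ell$. Let $V$ be the superspace with
basis $w_1,\dots,w_\ell$, where $w_k$ has parity $p(k)$.

Fix $\kappa\in\C$ with $\kappa\ne0$, and define an invariant form on $\fgl(V)=\fgl(m|n)$ by
$$
\langle a,b\rangle=(\kappa-m+n)\str(ab)+\str(a)\str(b).
$$
Let $\fg=\fgl(V)[t,t^{-1}]\oplus\C c\oplus\C\partial$, where $c$ is central and
$$
[at^r,bt^s]=[a,b]t^{r+s}+r\delta_{r,-s}\langle a,b\rangle c,\qquad [\partial,e_{ij}]=(j-i)e_{ij}.
$$
Here $e_{ij}=E_{\bar\imath\bar\jmath}\,t^{[j]-[i]}$ for $i,j\in\Z$, so that
$e_{ij}=e_{i+\ell,j+\ell}$. The element $c$ acts by $1$ on all modules.

If $m\ne n$, then the loops in $\fsl(m|n)$ act at level $\kappa-(m-n)$ and commute with a
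nondegenerate Heisenberg algebra. Thus $\kappa\neq0$ says that the level is noncritical, and the
irreducible characters of $\fg$ are those of affine $\fsl(m|n)$ times the character of a Fock
space. If $m=n$, the substitution $a\mapsto a+\str(a)/2\kappa$ identifies $\fg$ with the usual
affinization of $\fgl(n|n)$ at level $\kappa$.

Let $\fh$ be the span of $c$, $\partial$ and the $e_{kk}$. Let $\fn^+$ (resp.\ $\fn^-$) be the span
of the $e_{ij}$ with $i<j$ (resp.\ $i>j$), and put $\fb^\pm=\fh\oplus\fn^\pm$. For
$\mu\in\fh^*$ write $\mu_k=\mu(e_{kk})$. Let $\alpha_i=\alpha_{i+\ell}$ be the weight of
$e_{i,i+1}$. The weights $\alpha_1,\dots,\alpha_\ell$ are linearly independent, and an element
$\alpha$ of their $\Z$-span has height $\hgt\alpha=\alpha(\partial)$. Write $\mu\le\la$ if
$\la-\mu\in\sum\Z_{\ge0}\alpha_i$.

\subsection{\bf Truncations and Quotients of Category $\O$}\label{SS:Trunc}
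Category $\O$ consists of the $\fg$-modules $M=\bigoplus M^\mu$ with finite-dimensional weight
spaces whose weights lie below finitely many elements of $\fh^*$. It contains the Verma module
$M(\mu)$, with highest weight vector $v_\mu$, and its simple quotient $L(\mu)$.

The sum of $\langle a,b\rangle$ and half the Killing form is $\kappa\str(ab)$. Hence the Sugawara
construction gives a Casimir operator, which commutes with $\fg$ on every module in $\O$. After
adding a multiple of the central element $\sum e_{kk}$, it acts on $M(\mu)$ by
\begin{equation}\label{E:Casimir}
C(\mu)=\frac{\kappa}{\ell}\Big(\mu(\partial)+\sum_{k=1}^\ell k\mu_k\Big)
+\sum_{k=1}^\ell\Big(\frac{\sigma_k\mu_k(\mu_k-1)}2-\rho_k\mu_k\Big).
\end{equation}

For the rest of the paper fix a weight $\xi$, a scalar $\chi$ and an integer $N\ge0$. Following
\cite[\S\S4.1, 4.2]{BNW}, we first truncate at $\xi$ and then pass to a finite coideal. Let $\CC$
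be the category of modules in $\O$ whose weights are $\le\xi$ and on which the Casimir operator has
generalized eigenvalue $\chi$. We normalize parities by giving $M^\mu$ the parity of
$\sum p(k)(\xi_k-\mu_k)$. Put
$$
\Omega=\{\mu\le\xi\mid C(\mu)=\chi,\ \hgt(\xi-\mu)\le N\}.
$$
Every finite subset of a block lies in a set of this form. Since $\kappa\ne0$, an element $\mu$ of
$\Omega$ is determined by $\mu_1,\dots,\mu_\ell$.

For a weight $\fb^+$-module $X$, let $\overline X$ be its quotient by the sum of the $X^\gamma$ with
$\gamma\not\le\xi$. The functor $X\mapsto\overline X$ is exact. For $\mu\le\xi$, let $P(\mu)$ be the
generalized $\chi$-eigenspace of the Casimir operator on
$$
U(\fg)\otimes_{U(\fb^+)}\overline{U(\fb^+)\otimes_{U(\fh)}\C_\mu}.
$$
Then $\Hom_\fg(P(\mu),M)=M^\mu$ for $M\in\CC$, so $P(\mu)$ is projective in $\CC$. It has a finite
Verma flag whose highest weights $\gamma$ satisfy $\mu\le\gamma\le\xi$ and $C(\gamma)=\chi$. If
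$\mu\in\Omega$, the top factor is $M(\mu)$. Set
$$
P=\bigoplus_{\mu\in\Omega}P(\mu),\qquad A=\End_\fg(P)^{\op},
$$
and let $\CC(\Omega)$ be the category of finite-dimensional $A$-modules. The exact quotient functor
$M\mapsto M_\Omega=\Hom_\fg(P,M)$ kills the $L(\mu)$ with $\mu\notin\Omega$ and takes the others to
the distinct simple $A$-modules.

The following lemma is the analogue of \cite[Lemma 4.1(A), Prop.\ 4.2(A)]{BNW}.

\begin{lem}
For $\mu\in\Omega$, $M\in\CC$ and $i\ge0$, we have
$\Ext^i_{A}(M(\mu)_\Omega,M_\Omega)\cong\operatorname{H}^i(\fn^+,M)^\mu$.
\end{lem}

\begin{proof}
Start with the standard resolution $U(\fb^+)\otimes_{U(\fh)}(\Lambda^\bullet\fn^+\otimes\C_\mu)$ of
$\C_\mu$, where exterior powers are taken in the super sense. Apply $X\mapsto\overline X$, induce to
$\fg$, and take the generalized $\chi$-eigenspace. This gives a resolution $P_\bullet$ of $M(\mu)$ by
finite sums of modules $P(\gamma)$ with $\mu\le\gamma\le\xi$, and $\Hom_\fg(P_\bullet,M)$ is the
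$\mu$-weight space of the cochain complex of $\fn^+$. Each such $P(\gamma)$ is projective and has a
Verma flag with weights in $\Omega$, so it is a summand of a sum of copies of $P$. Therefore
$(P_\bullet)_\Omega$ is a projective resolution over $A$, and
$\Hom_A((P_\bullet)_\Omega,M_\Omega)=\Hom_\fg(P_\bullet,M)$.
\end{proof}

\subsection{\bf Rational Cherednik Algebras}\label{SS:Cherednik}
Put $R=\C[[\hbar]]$ and $K=\C((\hbar))$, and let $S$ denote one of $\C$, $R$, $K$. Let
$G=G(\ell,1,d)$. It is generated by the transpositions $s_{ab}$ and by commuting elements
$\zeta_1,\dots,\zeta_d$ of order $\ell$. With $\omega=e^{2\pi i/\ell}$, let $\zeta_a$ act on
$S[x]=S[x_1,\dots,x_d]$ by $x_a\mapsto\omega^{-1}x_a$, and put $B_S=S[x]\rtimes G$. The simple
$G$-modules $V(\bla)$ are indexed by the $\ell$-multipartitions
$\bla=(\la^{(1)},\dots,\la^{(\ell)})$ of $d$, where component $k$ corresponds to the eigenvalue
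$\omega^k$ of the $\zeta_a$.

Given $\theta_1,\dots,\theta_\ell\in S$, define $g_k=\bar k+\ell\theta_{\bar k}/\kappa$ for
$k\in\Z$. The rational Cherednik algebra $H_S$ of \cite{EG} is generated by $B_S$ and
$y_1,\dots,y_d$, and the $y_a$ are conjugate under $G$. We normalize its parameters by the action of
$y_d$ on the standard module $\Delta_S(\bla)=S[x]\otimes V(\bla)$. If $f$ is a monomial of degree $j$
in $x_d$ and $\zeta_dw=\omega^kw$, then
\begin{equation}\label{E:Dunkl}
\begin{split}
y_d(f\otimes w)={}&(j-g_k+g_{k-j})\,x_d^{-1}f\otimes w\\
&+\frac1\kappa\sum_{a<d}\sum_{r=0}^{\ell-1}
\zeta_a^r(\partial_{da}\otimes s_{ad})\zeta_a^{-r}(f\otimes w),
\end{split}
\end{equation}
where $\partial_{ab}f=(f-s_{ab}f)/(x_a-x_b)$. In the notation of \cite{Gr}, $c_0=-1/\kappa$ and the
parameters $d_k$ are the $g_k$, up to a common constant.

A box $b$ of $\bla$ has a component $k(b)$ and a content $\ct(b)$, which is its column number minus
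its row number. Put
$$
\val(b)=-k(b)+\frac\ell\kappa\big(\ct(b)-\theta_{k(b)}\big),\qquad
\val(\bla)=\sum_{b\in\bla}\val(b).
$$
Write $\bmu\preceq\bla$ if there is a bijection $b\mapsto b'$ from the boxes of $\bla$ to those of
$\bmu$ such that, at $\hbar=0$,
\begin{equation}\label{E:Order}
\val(b')-\val(b)\in\Z_{\ge0},\qquad \val(b')-\val(b)\equiv k(b)-k(b')\pmod\ell.
\end{equation}
This is a partial ordering. Let $\O(H_S)$ denote Category $\O$ for $H_S$. We omit the subscript
when $S=\C$, and write $L(\bla)$ for the simple head of $\Delta(\bla)$. We use the following known
facts.

\begin{itemize}
\item[(H1)] There is an Euler element $\eu\in H_S$ which commutes with $G$, satisfies
$[\eu,x_a]=x_a$ and $[\eu,y_a]=-y_a$, and acts on $1\otimes V(\bla)$ by $\val(\bla)$ \cite{GGOR}.
\item[(H2)] If $[\Delta(\bla):L(\bmu)]\ne0$, then $\bmu\preceq\bla$ \cite{Gr}.
\item[(H3)] $\O(H_R)$ is a highest weight category over $R$ with standard objects
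$\Delta_R(\bla)$, and its reduction modulo $\hbar$ is $\O(H)$ \cite{GGOR}, \cite[\S5]{Ro}. By (H2)
and BGG reciprocity \cite{GGOR}, the ordering can be taken to be $\preceq$.
\end{itemize}

\section{Coinvariants and Dunkl Operators}

\subsection{\bf Weights and Multipartitions}\label{SS:Param}
Choose $\tau\in\fh^*$ with $\tau(c)=\tau(\partial)=0$ and with $\tau_1,\dots,\tau_\ell$ linearly
independent over $\mathbb Q$. A weight module over $S$ is a module $M=\bigoplus M^\mu$ on which
$\fh$ acts on $M^\mu$ by $\mu+\hbar\tau$, where $\hbar=0$ if $S=\C$. The Casimir operator and the
modules $M_S(\mu)$ and $P_R(\mu)$ are defined as in Section \ref{SS:Trunc}. For $P_R(\mu)$ one keeps
the Casimir eigenvalues which are congruent to $\chi$ modulo $\hbar$.

Fix an integer $D\ge2N+1$. It will be enlarged in Section \ref{SS:Convex}. Put
$$
d=\ell D,\qquad \nu_k=\xi_k+D+\hbar\tau_k,\qquad \theta_k=\sigma_k(\nu_k-1)-\rho_k,
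$$
and let $H_S$ be the Cherednik algebra with these parameters. For $\mu\le\xi$ put
$d_k(\mu)=D+\xi_k-\mu_k$. These integers have sum $d$. When they are nonnegative, define a
multipartition $\bmu$ by
$$
\mu^{(k)}=\begin{cases}(d_k(\mu))&\text{if }p(k)=0,\\ (1^{d_k(\mu)})&\text{if }p(k)=1.\end{cases}
$$
For $\mu\in\Omega$ we have $d_k(\mu)\ge N+1$. The map $\mu\mapsto\bmu$ is a bijection from $\Omega$
onto a set $\bOm$ of multipartitions.

The contents in $\mu^{(k)}$ are $0,\sigma_k,\dots,(d_k(\mu)-1)\sigma_k$. Adding them and comparing
with \eqref{E:Casimir} gives
\begin{equation}\label{E:Euler}
\val(\bmu)=\frac\ell\kappa\,C(\mu+\hbar\tau)+\hgt(\xi-\mu)+\text{const},
\end{equation}
with a constant independent of $\mu$. Moreover, for distinct $\la,\mu\in\Omega$,
\begin{equation}\label{E:Generic}
C(\la+\hbar\tau)-C(\mu+\hbar\tau)=\hbar\sum_k\sigma_k\tau_k(\la_k-\mu_k)\ne0.
\end{equation}

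\subsection{\bf The Functor $F$}\label{SS:Functor}
Let $E=\C[x]\otimes V$, with $x$ even and of degree one. For integers $k\ge q$ put
$w_k^q=x^{k-q}w_{\bar k}$, so that $w_{k+\ell}^{q+\ell}=w_k^q$. Let $e_{ij}$ ($i\ge j$) and $\zeta$
act on $E$ by
\begin{equation}\label{E:Action}
e_{ij}w_k^q=\begin{cases}w_{k+i-j}^q&\text{if }k\equiv j\pmod\ell,\\0&\text{otherwise,}\end{cases}
\qquad\quad \zeta w_k^q=\omega^qw_k^q.
\end{equation}
The $e_{ij}$ commute with $x$ and $\zeta$. Let the symmetric group permute the factors of
$E^{\otimes d}$ with the usual signs. Then $B_\C$ acts on $E^{\otimes d}$, and commutes with
$\fn^-$ and the $e_{kk}$.

For a weight $\fb^-$-module $M$ over $S$ with weights $\le\xi$, define
$$
F(M)=\operatorname{H}_0(\fn^-,M\otimes E^{\otimes d})^\nu,
$$
where the superscript denotes the subspace on which each $e_{kk}$ acts by $\nu_k$. This is a graded
$B_S$-module: for $v\in M^\mu$, the degree of $v\otimes w$ is $\hgt(\xi-\mu)+\deg w$.

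Let $\mu\in\Omega$. Since $M_S(\mu)$ is free over $U(\fn^-)$, we can identify $F(M_S(\mu))$ with
$v_\mu\otimes S[x]\otimes V'$, where $V'$ is the subspace of $V^{\otimes d}$ of weight
$(d_1(\mu),\dots,d_\ell(\mu))$. The $G$-module $V'$ is induced from the line spanned by
$$
w_\mu=w_1^{\otimes d_1(\mu)}\otimes\dots\otimes w_\ell^{\otimes d_\ell(\mu)},
$$
which is a module for $G_\mu=\prod_kG(\ell,1,d_k(\mu))$. Thus $V'=V(\bmu)$, and
\begin{equation}\label{E:Standard}
F(M_S(\mu))=\Delta_S(\bmu)
\end{equation}
as $B_S$-modules, with lowest degree $\hgt(\xi-\mu)$.

Let $\PP_S$ be the category of $\fb^-$-modules which are isomorphic to finite direct sums of the
$M_S(\mu)$, $\mu\in\Omega$. Its morphisms are all $\fb^-$-homomorphisms.

\begin{lem}[A]
The functor $F$ from $\PP_S$ to graded $B_S$-modules is fully faithful.
\end{lem}

\begin{proof}
All the spaces and maps involved are obtained from the case $S=\C$ by extension of scalars, so
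assume $S=\C$. Let $\la,\mu\in\Omega$. Let $X\subseteq E^{\otimes d}$ be the space of tensors which
transform under $G_\mu$ as $w_\mu$ does. By Frobenius reciprocity, a graded homomorphism
$F(M(\mu))\to F(M(\la))$ is the same as an element of $X$ of weight $(d_k(\la))_k$ and degree
$\hgt(\la-\mu)$. This degree is at most $N$. A $\fb^-$-homomorphism $M(\mu)\to M(\la)$ is given by
an element $u\in U(\fn^-)^{\mu-\la}$, and $F$ sends it to $\pm u^*w_\mu$, where $*$ is the antipode.
So it suffices to show that
$$
U(\fn^-)\longrightarrow X,\qquad u\mapsto uw_\mu,
$$
is bijective in degrees at most $N$, where $e_{ik}$ has degree $i-k$.

Let $E^k$ be the span of the $w_i^k$, $i\ge k$. Then $X$ is the tensor product over $k=1,\dots,\ell$
of the $d_k(\mu)$th supersymmetric power of $E^k$ if $p(k)=0$, and of the superexterior power if
$p(k)=1$. It therefore has a basis of monomials in the $w_i^k$, in which $w_i^k$ may be repeated
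exactly when $p(i)=p(k)$, that is, when $e_{ik}$ is even. Call a factor $w_i^k$ \emph{raised} if
$i>k$. A monomial is determined by its raised factors. In degrees at most $N$ these can be chosen
freely, because $d_k(\mu)\ge N$. Hence $e_{ik}\leftrightarrow w_i^k$ matches the PBW basis of
$U(\fn^-)$ with this basis in those degrees. A PBW monomial of length $r$ sends $w_\mu$ to a nonzero
multiple of the matching monomial, plus terms with fewer than $r$ raised factors. The map is thus
triangular with nonzero diagonal entries.
\end{proof}

\begin{lem}[B]
Let $M\in\PP_R$, $\mu\in\Omega$ and $1\le k\le\ell$. Let $w'\in V^{\otimes(d-1)}$ be obtained from
$w_\mu$ by deleting one factor $w_k$. Then the map
$$
\bigoplus_{j>k}M^{\mu+\alpha_k+\dots+\alpha_{j-1}}\longrightarrow F(M),\qquad
(v_j)\mapsto\sum_jv_j\otimes w'\otimes w_j^k,
$$
is a split injection of $R$-modules.
\end{lem}

\begin{proof}
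We may assume $M=M_R(\la)$. The map is then obtained by extension of scalars from $\C$, so we need
only prove injectivity over $\C$. Suppose $\sum_ju_j(w'\otimes w_j^k)=0$, where the
$u_j\in U(\fn^-)$ have degree at most $N$ and are not all zero. Let $r$ be the greatest length of a
PBW monomial occurring in some $u_j$. The part of the sum with $r$ raised factors among the first
$d-1$ is $\sum_j(u_jw')_r\otimes w_j^k$, where $(\ )_r$ denotes the part with $r$ raised factors.
Hence $(u_jw')_r=0$ for all $j$. But $w'$ contains each $w_i$ at least $N$ times, so the triangularity
in the proof of Lemma (A) applies to $w'$. It shows that no $u_j$ contains a monomial of length $r$,
a contradiction.
\end{proof}

\subsection{\bf The Dunkl Operator}\label{SS:Dunkl}
For $r\in\Z$ put
$$
T_r=\sum_{i=1}^\ell\sigma_{i+r}\,e_{i,i+r}\otimes e_{i+r,i}.
$$
Define operators $Z$ on $E\otimes E$ and $\beta$ on $S\otimes E$ by
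\begin{align}
Z(w_k^q\otimes w_l^{q'})&=(-1)^{p(k)p(l)}
\Big(\sum_{i<k}-\sum_{i<l+q-q'}\Big)\,w_i^q\otimes w_{k+l-i}^{q'},\label{E:Z}\\
\beta(w_k^q)&=\frac\kappa\ell\,(g_k-g_q-k+q)\,w_k^q.\notag
\end{align}
Both sums in \eqref{E:Z} run over $i\equiv l\pmod\ell$. All but finitely many terms cancel, and the
remaining ones lie in $E\otimes xE$. Note also that $\beta$ has image in $S\otimes xE$.

Let $M$ be a weight $\fg$-module over $S$ with weights $\le\xi$. Number the factors of
$M\otimes E^{\otimes d}$ by $0,1,\dots,d$, and use superscripts to show where an operator acts. Put
\begin{equation}\label{E:Y}
Y=\sum_{r>0}T_r^{(0,d)}+\sum_{a=1}^{d-1}Z^{(a,d)}+\beta^{(d)}.
\end{equation}
The first sum is finite on each vector. The operator $Y$ commutes with the $e_{kk}$ and with
$\fg$-homomorphisms, and its image lies in the image of $x_d$.

\begin{prop}
The operator $Y$ descends to $F(M)$. If $M=M_S(\mu)$ with $\mu\in\Omega$, then under
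\eqref{E:Standard} it acts as $-\frac\kappa\ell\,x_dy_d$.
\end{prop}

\begin{proof}
On vectors of weight $\nu$ with last factor $w_k^q$, the operator $\sum_{a=0}^{d-1}T_0^{(a,d)}$ is
the scalar $\sigma_k(\nu_{\bar k}-1)$. So on the $\nu$-weight space $Y$ agrees with
$$
Y'=\sum_{r\ge0}T_r^{(0,d)}+\sum_{a=1}^{d-1}(Z+T_0)^{(a,d)}+\beta'^{(d)},
$$
where, by the definitions of $g_k$ and $\theta_k$,
$$
\beta'(w_k^q)=\Big(-\rho_{\bar k}-\kappa[k]+\frac\kappa\ell(q-g_q)\Big)w_k^q.
$$
Let $z=e_{kl}$ with $h=k-l>0$, and put $j=[k]-[l]$, so that $z=E_{\bar k\bar l}\,t^{-j}$. For the
first assertion it is enough to show that $[z,Y']$ has image in $\fn^-(M\otimes E^{\otimes d})$.

The tensor $\sum\sigma_bE_{ab}\otimes E_{ba}$ is $\fgl(V)$-invariant. In the loop algebra, without
its central extension, this gives $[z\otimes1,T_r]+[1\otimes z,T_{r-h}]=0$. Hence
\begin{equation}\label{E:Delta}
\Big[z\otimes1+1\otimes z,\ \sum_{r\ge0}T_r\Big]
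=\sum_{r=0}^{h-1}\sum_{i=1}^\ell\sigma_{i+r}\,[z,e_{i,i+r}]\otimes e_{i+r,i}.
\end{equation}
Denote the right side by $\delta$. Its first tensor factors lie in $\fn^-$.

The commutator of $z$ with $Z+T_0$ on $E\otimes E$ is also $\delta$. To see this, fix $q,q'$, allow
all integers as lower indices in \eqref{E:Action}, and allow formal infinite sums. The first sum in
\eqref{E:Z} is then $\sum_{r>0}T_r$. The second is the sum, over the integers $s$ with
$s\ell<q-q'$, of the operators
$$
w_a^q\otimes w_b^{q'}\mapsto(-1)^{p(a)p(b)}\,w_{b+s\ell}^q\otimes w_{a-s\ell}^{q'},
$$
and each of these commutes with the loop algebra.

On $M$ the central extension contributes one more term, coming from $T_h$. Put
$J=\sum_{i=1}^\ell e_{i+h,i}$ if $\ell$ divides $h$, and $J=0$ otherwise. By the definition of
$\langle\ ,\ \rangle$, this term acts on the last factor by
\begin{equation}\label{E:T1}
-j(\kappa-m+n)\,z-j\sigma_kJ.
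\end{equation}
Next, $\sigma_l+\dots+\sigma_{k-1}=\rho_{\bar k}-\rho_{\bar l}+j(m-n)$, and therefore
\begin{equation}\label{E:T2}
[z,\beta']=\big(\sigma_l+\dots+\sigma_{k-1}+j(\kappa-m+n)\big)\,z.
\end{equation}
The remaining part of $[z,Y']$ is $\sum_{a=0}^{d-1}\delta^{(a,d)}$. Modulo the image of $\fn^-$, we
can move the first tensor factor of $\delta$ onto the last copy of $E$, with a change of sign. We
obtain the following operator on that copy:
\begin{equation}\label{E:T3}
-\sum_{r=0}^{h-1}\sum_{i=1}^\ell\sigma_{i+r}\,[z,e_{i,i+r}]\,e_{i+r,i}
=-(\sigma_l+\dots+\sigma_{k-1})\,z+j\sigma_kJ.
\end{equation}
Indeed, $\sum_i\sigma_{i+r}\,z\,e_{i,i+r}e_{i+r,i}=\sigma_{l+r}z$. The product
$e_{i,i+r}\,z\,e_{i+r,i}$ vanishes unless $i+r\equiv k\equiv l\pmod\ell$. In that case $z$ is even,
$h=j\ell$, and the product is $e_{k-r,l-r}$; the sum of these over $r$ is $jJ$. The operators
\eqref{E:T1}, \eqref{E:T2} and \eqref{E:T3} add up to zero, which proves the first assertion.

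On $v_\mu\otimes E^{\otimes d}$ the first sum in \eqref{E:Y} vanishes. The operator $\beta^{(d)}$ is
$-\frac\kappa\ell x_d$ times the first term of \eqref{E:Dunkl}. Finally,
$$
x_2\,\partial_{12}(x_1^ax_2^b)=\Big(\sum_{a'<a}-\sum_{a'<b}\Big)x_1^{a'}x_2^{a+b-a'}.
$$
Comparing this with \eqref{E:Z}, where $a=k-q$, $b=l-q'$ and $a'=i-q$, we see that $Z$ is the part
of $x_2(\partial_{12}\otimes s_{12})$ which preserves the eigenvalue of $\zeta_1$. Thus
$$
Z^{(a,d)}=-\frac1\ell\,x_d\sum_{r=0}^{\ell-1}\zeta_a^r(\partial_{da}\otimes s_{ad})\zeta_a^{-r},
$$
and the second assertion follows from \eqref{E:Dunkl}.
\end{proof}

\section{Equivalences}

We first compare modules with standard flags over $R$. We then show that $\bOm$ indexes a
subquotient of $\O(H)$, and recover both abelian categories from their projective objects.

\subsection{\bf Modules with Standard Flags}\label{SS:Flags}
Let $\CC_R^\Delta$ be the category of weight $\fg$-modules over $R$ which have a finite filtration
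with factors $M_R(\mu)$, $\mu\in\Omega$. Let $\HH_R^\Delta$ be the category of $H_R$-modules which
have a finite filtration with factors $\Delta_R(\bmu)$, $\bmu\in\bOm$. A subscript $K$ denotes
extension of scalars.

A module $M\in\CC_R^\Delta$ restricts to an object of $\PP_R$, because Verma modules are projective
as weight $\fb^-$-modules. By \eqref{E:Generic}, the Casimir operator splits $M_K$ into summands,
each filtered by copies of a single Verma module. Such a summand is induced from its highest weight
space. So $M_K$ is a direct sum of Verma modules.

Now let $X\in\HH_R^\Delta$. The Euler element acts locally finitely on $X$, and the residues of its
eigenvalues modulo $\hbar$ define a grading which is preserved by all $H_R$-homomorphisms. By
\eqref{E:Euler}, a single shift makes the lowest degree of $\Delta_R(\bmu)$ equal to
$\hgt(\xi-\mu)$ for all $\mu\in\Omega$. We use this grading, which agrees with the one in
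\eqref{E:Standard}. Standard modules are projective over $B_R$, so $X$ is a direct sum of them as a
graded $B_R$-module. The operator $\eu-\deg$ commutes with $H_R$, and by \eqref{E:Euler} and
\eqref{E:Generic} it acts on the $\Delta_K(\bmu)$ by distinct scalars. As before, it follows that
$X_K$ is a direct sum of standard modules as a graded $H_K$-module. It also follows that
$\Hom_{H_K}(\Delta_K(\bmu),\Delta_K(\bla))$ is $K$ for $\la=\mu$ and zero otherwise.

\begin{thm}
The functor $F$ defines an equivalence $\CC_R^\Delta\to\HH_R^\Delta$ which takes $M_R(\mu)$ to
$\Delta_R(\bmu)$. It preserves and reflects short exact sequences.
\end{thm}

\begin{proof}
Let $M\in\CC_R^\Delta$. Then $F(M)$ is free over $R[x]$ and $YF(M)\subseteq x_dF(M)$. So we can
define $y_d=-\frac\ell\kappa x_d^{-1}Y$ on $F(M)$, naturally in $M$, and define the other $y_a$ by
conjugation. The relations of $H_R$ can be checked on $F(M_K)$. There they hold by Proposition
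\ref{SS:Dunkl}, since $M_K$ is a sum of Verma modules. Short exact sequences in $\CC_R^\Delta$ split
over $\fb^-$, so $F$ preserves them, and $F(M)\in\HH_R^\Delta$. Short exact sequences in
$\HH_R^\Delta$ split as sequences of graded $B_R$-modules, so $F$ reflects them by Lemma
\ref{SS:Functor}(A).

The same lemma shows that $F$ is faithful, and that any $H_R$-homomorphism $F(M)\to F(M')$ equals
$F(f)$ for a $\fb^-$-homomorphism $f$. By the computation of homomorphisms over $K$ given above,
$F$ is full on direct sums of the $\fg$-modules $M_K(\mu)$. Hence $F(f_K)=F(f')$ for some
$\fg$-homomorphism $f'$. Lemma \ref{SS:Functor}(A) over $K$ gives $f_K=f'$, so $f$ is a
$\fg$-homomorphism. Thus $F$ is full.

It remains to show that every $X\in\HH_R^\Delta$ lies in the essential image. As a graded
$B_R$-module, $X=F(M)$ for some $M\in\PP_R$. As a graded $H_K$-module, $X_K\cong F(M')$ for a direct
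sum $M'$ of Verma modules over $K$. By Lemma \ref{SS:Functor}(A), this isomorphism comes from a
$\fb^-$-isomorphism $M_K\cong M'$. Use it to make $M_K$ a $\fg$-module. The operator $Y$ on $F(M_K)$
is then the operator $-\frac\kappa\ell x_dy_d$ of $X_K$, so it preserves the lattice $F(M)$.

We claim that $\fg$ preserves the lattice $M$. Let $v\in M^\mu$ with $\mu\in\Omega$, let
$1\le k\le\ell$, and take $w'$ as in Lemma \ref{SS:Functor}(B). The operators $Z$ and $\beta$ vanish
in degree zero, so
$$
Y(v\otimes w'\otimes w_k)=\sum_{j>k}\pm\,e_{kj}v\otimes w'\otimes w_j^k.
$$
The left side lies in $F(M)$. By Lemma \ref{SS:Functor}(B), $e_{kj}v\in M$ for all $j>k$. Hence
$\fg v\subseteq M$. Such vectors $v$ generate $M$ over $R\otimes U(\fn^-)$, and
$\fg\,U(\fn^-)\subseteq U(\fn^-)\,\fg$, so the claim follows.

Finally, filter $M$ by the $\fb^-$-submodules generated by the $M^\mu$ with $\hgt(\xi-\mu)\le i$,
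for $i=0,\dots,N$. These are $\fg$-submodules, and the successive quotients are direct sums of Verma
modules. So $M\in\CC_R^\Delta$, and $F(M)=X$ as $H_R$-modules.
\end{proof}

\subsection{\bf Convexity}\label{SS:Convex}
Most multipartitions are not made of single rows and columns. The next lemma shows that the others
cannot lie between two elements of $\bOm$. In this subsection $\hbar=0$.

\begin{lem}
Suppose $D$ is sufficiently large. If $\bmu\preceq\bga\preceq\bla$ with $\bla,\bmu\in\bOm$, then
$\bga\in\bOm$.
\end{lem}

\begin{proof}
Choose an $\mathbb R$-linear map $\varphi\colon\C\to\mathbb R$ with $\varphi(1)=1$ and
$\varphi(1/\kappa)\ne0$, and write $\varphi(b)$ for $\varphi(\val(b))$. For $\mu\in\Omega$, the last
box of $\mu^{(k)}$ has value $-k-\frac\ell\kappa(\sigma_k\mu_k-\rho_k)$, which does not depend on
$D$. Hence there is a constant $r_0>0$, independent of $D$, such that $|\varphi(b)|\le r_0$ for every
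box $b$ which belongs to some element of $\bOm$ but not to all of them.

Let $b\mapsto b'\mapsto b''$ be bijections from $\bla$ to $\bga$ to $\bmu$ as in \eqref{E:Order}.
Then $\varphi(b)\le\varphi(b')\le\varphi(b'')$. For $r>r_0$, the multipartitions $\bla$ and $\bmu$
have the same number of boxes with $\varphi\ge r$, so $\varphi(b'')\ge r$ implies $\varphi(b)\ge r$.
Taking $r=\varphi(b')$, we find that $\varphi(b')>r_0$ forces $\val(b')=\val(b)$. In the same way,
$\varphi(b')<-r_0$ forces $\val(b')=\val(b'')$. By \eqref{E:Order}, every box $b'$ of $\bga$ with
$|\varphi(b')|>r_0$ therefore has the same component and content as a box of $\bla$ or of $\bmu$.

No box in component $k$ of $\bla$ or $\bmu$ has content $-\sigma_k$. A box with this component and
content has value $-k-\frac\ell\kappa(\sigma_k(\xi_k+D)-\rho_k)$, and so $|\varphi|>r_0$ on it for
large $D$. Thus $\bga$ has no such box. This says that $\gamma^{(k)}$ is a row if $p(k)=0$ and a
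column if $p(k)=1$.

Now put $h(b)=\val(b')-\val(b)$, and define the weight
$$
\gamma=\la-\sum_{b\in\bla}\big(\alpha_{k(b)-1}+\alpha_{k(b)-2}+\dots+\alpha_{k(b)-h(b)}\big)\le\xi.
$$
The term indexed by $b$ lowers $d_{k(b)}$ by one and raises $d_{k(b')}$ by one. So $\bga$ is the
multipartition attached to $\gamma$. Since $\hgt(\la-\gamma)=\val(\bga)-\val(\bla)$, equation
\eqref{E:Euler} gives $C(\gamma)=\chi$. Since $\val(\bmu)-\val(\bga)\ge0$, it also gives
$\hgt(\xi-\gamma)\le\hgt(\xi-\mu)\le N$. Hence $\gamma\in\Omega$.
\end{proof}

\subsection{\bf Characters and $\fn^+$-Cohomology}\label{SS:Main}
From now on $D$ is as in Lemma \ref{SS:Convex}. Let $\Pi$ be the ideal generated by $\bOm$ for the
ordering $\preceq$. By the lemma, $\bOm$ is a coideal in $\Pi$. Let $\O(H)_\Pi$ be the Serre
subcategory of $\O(H)$ generated by the $L(\bga)$, $\bga\in\Pi$. Let $\HH(\bOm)$ be its quotient by
the Serre subcategory generated by the $L(\bga)$ with $\bga\notin\bOm$. This is a highest weight
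category with poset $\bOm$ \cite{CPS}.

\begin{thm}
Let $\kappa\ne0$, and let $\xi$, $\chi$ and $N$ be arbitrary. There is an equivalence
$$
\CC(\Omega)\simeq\HH(\bOm)
$$
under which $M(\mu)_\Omega$ and $L(\mu)_\Omega$ correspond to the images of $\Delta(\bmu)$ and
$L(\bmu)$, for all $\mu\in\Omega$.
\end{thm}

\begin{proof}
Let $P_R=\bigoplus_{\mu\in\Omega}P_R(\mu)$. By (H3), the truncation of $\O(H_R)$ to $\Pi$ contains a
projective cover $P'_R(\bmu)$ of $\Delta_R(\bmu)$ for each $\bmu\in\bOm$. The kernel of
$P'_R(\bmu)\to\Delta_R(\bmu)$ is filtered by modules $\Delta_R(\bga)$ with $\bga\in\Pi$ and
$\bga\succ\bmu$. These $\bga$ lie in $\bOm$, so $P'_R=\bigoplus_{\bmu\in\bOm}P'_R(\bmu)$ belongs to
$\HH_R^\Delta$.

The functor $\Hom(P_R,-)$ is exact on $\CC_R^\Delta$. By induction on the length of a flag, each
object of $\CC_R^\Delta$ is a quotient of a finite sum of copies of $P_R$, with kernel in
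$\CC_R^\Delta$. The same two statements hold for $P'_R$ in $\HH_R^\Delta$. By Theorem \ref{SS:Flags},
each of $F(P_R)$ and $P'_R$ is therefore a summand of a finite sum of copies of the other. So
$\End(P_R)^{\op}$ and $\End(P'_R)^{\op}$ are Morita equivalent over $R$, and the equivalence takes
$\Hom(P_R,M_R(\mu))$ to $\Hom(P'_R,\Delta_R(\bmu))$.

These algebras and modules commute with reduction modulo $\hbar$. For $P_R$ this holds because
$\Hom(P_R(\mu),M)=M^\mu$, and for $P'_R$ it follows from (H3). The reduced algebras have module
categories $\CC(\Omega)$ and $\HH(\bOm)$. We obtain an equivalence which matches the standard
objects, and hence also their simple heads.
\end{proof}

\begin{cor}
Let $\la,\mu\in\Omega$. Then
\begin{itemize}
\item[(a)] $[M(\la):L(\mu)]=[\Delta(\bla):L(\bmu)]$;
\item[(b)] the coefficient of $\ch M(\mu)$ in $\ch L(\la)$ equals the coefficient of
$[\Delta(\bmu)]$ in $[L(\bla)]$;
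\item[(c)] $\operatorname{H}^i(\fn^+,L(\la))^\mu\cong\Ext^i_{\O(H)}(\Delta(\bmu),L(\bla))$ for all
$i\ge0$.
\end{itemize}
\end{cor}

\begin{proof}
Part (a) holds because the two quotient functors are exact. The sets $\Omega$ and $\bOm$ are convex
in the posets indexing the two unitriangular multiplicity matrices. So inversion commutes with
restriction to these sets, and (b) follows from (a).

For (c), extension groups in $\O(H)_\Pi$ agree with those in $\O(H)$ \cite{CPS}. The minimal
projective resolution of $\Delta(\bmu)$ in $\O(H)_\Pi$ involves only projectives indexed by $\bOm$.
Hence $\Ext^i(\Delta(\bmu),L(\bla))$ is unchanged on passing to $\HH(\bOm)$. Now apply the theorem
and Lemma \ref{SS:Trunc}.
\end{proof}

Given any weight $\la$, take $\xi=\la$ and $\chi=C(\la)$. Only weights $\mu\le\la$ with
$C(\mu)=\chi$ occur in the expansion of $\ch L(\la)$ in Verma characters. Thus (b) gives
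$\dim L(\la)^{\la-\alpha}$ whenever $\hgt\alpha\le N$. Since $N$ is arbitrary, it gives the whole
character.

\section{Kazhdan-Lusztig Polynomials and Koszulity}\label{S:KL}

\subsection{}\label{SS:KL}
Assume now that $\kappa=\pm e$ for an integer $e\ge2$, and that $\xi_1,\dots,\xi_\ell\in\Z$. Then
the $\theta_k$ are integers at $\hbar=0$. For a multipartition $\bla$, put
$$
(\theta'_k,\la'^{(k)})=
\begin{cases}(\theta_k,\ \la^{(k)})&\text{if }\kappa<0,\\
(-\theta_k,\ \text{the transpose of }\la^{(k)})&\text{if }\kappa>0.\end{cases}
$$
Fix a large integer $u$, and let $n_k=u-\theta'_k$ and $n_*=n_1+\dots+n_\ell$. Define
$\bla^\natural\in\Z^{n_*}$ by concatenating $\ell$ strings, where the $k$th string lists the integers
$$
\theta'_k+r-\la'^{(k)}_r\qquad(1\le r\le n_k)
$$
in decreasing order.

Let $W$ be the affine symmetric group on $n_*$ letters, with length function $l$ and
Kazhdan-Lusztig polynomials $P_{\pi,\pi'}$. Its Coxeter generators act on $\Z^{n_*}$ by the adjacent
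transpositions and by
$$
(a_1,\dots,a_{n_*})\mapsto(a_{n_*}-e,\,a_2,\dots,a_{n_*-1},\,a_1+e).
$$
Each orbit contains a unique point $o$ with $o_1\le\dots\le o_{n_*}\le o_1+e$.

A positively graded quasi-hereditary algebra is \emph{standard Koszul} if its left and right
standard modules have linear projective resolutions. Such an algebra is Koszul \cite{ADL}. We use
two further results from the literature.

\begin{itemize}
\item[(H4)] $\O(H)$ is equivalent to a Serre subcategory of the parabolic Category $\O$ of type
$(n_1,\dots,n_\ell)$ for affine $\fgl_{n_*}$ at level $-e-n_*$. The equivalence takes $\Delta(\bla)$
to the parabolic Verma module whose $\rho$-shifted highest weight has finite part $\bla^\natural$
\cite{RSVV,Lo}.
\item[(H5)] $\O(H)$ is the module category of a standard Koszul algebra \cite{RSVV,SVV}.
\end{itemize}
Statement (H4) is the conjecture of \cite{VV}. To fit our numbering of the components, we have
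composed it with the automorphism $(a_i)\mapsto(u+1-a_{n_*+1-i})$. The case $\kappa>0$ reduces to the
case $\kappa<0$ by twisting with the sign character of the symmetric group. By \eqref{E:Dunkl}, this
twist negates $\kappa$ and the $\theta_k$, and it transposes each component.

\begin{thm}
Let $\kappa$ and $\xi$ be as above, and let $\la,\mu\in\Omega$. Write $\bla^\natural=\pi_\la o$, with
$o$ as above and $\pi_\la\in W$ of minimal length. Then
\begin{itemize}
\item[(a)] the coefficient of $\ch M(\mu)$ in $\ch L(\la)$ is
$$
\sum_{\pi\in W,\ \pi o=\bmu^\natural}(-1)^{l(\pi_\la)-l(\pi)}P_{\pi,\pi_\la}(1);
$$
\item[(b)] $A$ is Morita equivalent to a standard Koszul algebra, and in particular to a Koszul
algebra.
\end{itemize}
\end{thm}

\begin{proof}
(a) By Corollary \ref{SS:Main}(b) and (H4), we need the coefficient of the parabolic Verma character
indexed by $\bmu^\natural$ in the irreducible character indexed by $\bla^\natural$. A parabolic Verma
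character is an alternating sum of ordinary Verma characters, exactly one of which is dominant for
the Levi subalgebra. So the required number is also the coefficient of the ordinary Verma character
indexed by $\bmu^\natural$. At negative level the simple module indexed by $\pi_\la o$ has character
$\sum_\pi(-1)^{l(\pi_\la)-l(\pi)}P_{\pi,\pi_\la}(1)\ch M(\pi o)$, where weights are $\rho$-shifted
\cite{KT1,KT2}. This gives (a).

(b) Let $A'$ be the algebra in (H5). Let $\epsilon$ and $\epsilon'$ be the sums of the degree zero
primitive idempotents indexed by the complement of $\Pi$ and by $\bOm$, respectively. Put
$A''=A'/A'\epsilon A'$. By Theorem \ref{SS:Main}, $A$ is Morita equivalent to
$\epsilon'A''\epsilon'$.

Take a linear projective resolution of $\Delta(\bmu)$ over $A'$, where $\bmu\in\bOm$. It involves
only projectives indexed by elements $\bga\succeq\bmu$, and its syzygies have standard flags. The
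functor $A''\otimes_{A'}-$ is exact on modules with standard flags, so it produces a linear
resolution over $A''$. All projectives in this resolution are indexed by $\bOm$. Multiplying by
$\epsilon'$ therefore gives a linear projective resolution over $\epsilon'A''\epsilon'$. The same
argument applies to right modules.
\end{proof}

\begin{rems}
1. Suppose $\kappa<0$, and put $a_k=\sigma_k\mu_k-\rho_k+p(k)$. The $k$th string of $\bmu^\natural$
consists of a fixed interval together with the point $a_k$ if $p(k)=0$, and of a fixed interval with
the point $a_k$ removed if $p(k)=1$. So part (a) is an affine form of the dictionary between
$\fgl(m|n)$ and parabolic Category $\O$ in \cite{CLW,BLW}.

2. Theorem \ref{SS:Main} and its corollary require no integrality. In particular, they apply at
fractional and irrational levels. For such parameters the decomposition numbers of $\O(H)$ are again
given by canonical bases of Fock spaces; we refer to \cite{We} for them and do not rewrite them here.

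3. The critical level $\kappa=0$ is not covered, since the Casimir operator no longer separates the
deformed Verma modules. We also do not treat the affine orthosymplectic and exceptional
superalgebras. It would be interesting to know which algebras should replace $H$ in those cases.
\end{rems}

\end{document}
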